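\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\newcommand{\var}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\bS}{\mathbb S}
\newcommand{\bG}{\mathbb G}
\newcommand{\bV}{\mathbb V}
\allowdisplaybreaks

\title[The nonlinear Schwarzschild criterion]{The viscous gas without heat conduction under gravity: Global existence and the nonlinear Schwarzschild criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
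\subjclass[2020]{35Q30; 76N10; 76E20.}
\keywords{Compressible Navier--Stokes equations; Zero heat conductivity; Partial dissipation; Stratification; Global existence; Nonlinear stability.}

\begin{document}

\begin{abstract}
We study the three-dimensional Navier--Stokes equations for a polytropic gas with zero heat conductivity, in a bounded container with no-slip walls and under a gravitational potential of any size. The entropy is not diffused, and it drives the flow through buoyancy. We prove that every rest state whose entropy is a nondecreasing function of the potential is nonlinearly stable. Data that are close to it in $L^2$ and bounded in a stronger norm generate a unique global strong solution, which stays close to it and approaches hydrostatic balance. Neutral layers and density jumps are allowed, and the initial density need not have any regularity. Conversely, a smooth rest state whose entropy decreases somewhere is nonlinearly unstable. For smooth rest states, Schwarzschild's criterion is thus necessary and sufficient for nonlinear stability.
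\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
A gas at rest under gravity is stratified, and one of the oldest questions about atmospheres and stars is whether the stratification survives a small disturbance. The classical answer is Schwarzschild's criterion \cite{Sch}: if the parcels of gas exchange no heat, the rest state should be stable precisely when the entropy does not decrease with height.

We examine this criterion for the equations of a viscous gas that does not conduct heat:
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\partial_t\rho+\dive(\rho u)=0,\\
&\rho(\partial_tu+u\cdot\nabla u)+\nabla P=\cL u-\rho\nabla\Phi,\\
&\partial_tP+u\cdot\nabla P+\gamma P\dive u=(\gamma-1)Q(\nabla u).
\end{aligned}
\right.
\end{equation}
The gas fills a bounded connected open set $\Omega\subset\mathbb R^3$ with smooth boundary. Its density, velocity and pressure are $\rho$, $u$ and $P$, the adiabatic exponent is $\gamma>1$, and the entropy is $s=\log(P\rho^{-\gamma})$. For a matrix $E$ we set
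\[
\bS(E)=\mu(E+E^{\top})+\lambda(\tr E)\,{\rm Id},\qquad Q(E)=\bS(E):E,
\]
where $\mu>0$ and $2\mu+3\lambda\ge0$, so that $Q\geq0$. The viscous force is $\cL u=\dive\bS(\nabla u)$. We impose
\begin{equation}\label{data}
u|_{\partial\Omega}=0,\qquad (\rho,u,P)|_{t=0}=(\rho_0,u_0,P_0).
\end{equation}
The potential $\Phi\in C^\infty(\overline\Omega)$ satisfies $\nabla\Phi\ne0$ almost everywhere. Uniform gravity, $\Phi=gx_3$, is the main example.

Let $I=\Phi(\overline\Omega)$, and let $\pi:I\to(0,\infty)$ be a Lipschitz function with $\operatorname{ess\,sup}\pi'<0$. It defines a \emph{rest state} $(\bar\rho,0,\bar P)$ through
\begin{equation}\label{rest}
\frac{\gamma}{\gamma-1}\bar P^{\frac{\gamma-1}{\gamma}}=\pi(\Phi),\qquad \bar\rho=-\pi'(\Phi)\bar P^{\frac1\gamma}.
\end{equation}
Indeed, $\nabla\bar P=-\bar\rho\nabla\Phi$. Every hydrostatic state that depends on $x$ through $\Phi$, with density and pressure between positive constants, has this form. Since $\bar s=-\gamma\log(-\pi'(\Phi))$, Schwarzschild's criterion reads
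\begin{equation}\label{S}
\bar s\ \text{is a nondecreasing function of }\Phi,\quad\text{that is,}\quad \pi\ \text{is convex}.
\end{equation}

The criterion is well understood for the linearized equations; see Lebovitz \cite{Le}. The nonlinear theory of Matsumura--Nishida \cite{MN} and Matsumura--Padula \cite{MP} allows potential forces, but it concerns models in which all modes are damped. Without heat conduction this property, and with it the Shizuta--Kawashima condition, is lost. In the absence of gravity, global solutions near constant states were obtained by Liu--Zeng \cite{LZ} on the line, by Duan--Ma \cite{DuM} in $\mathbb R^3$, and by Wu \cite{Wu} in bounded domains. Recent works treat one-dimensional composite waves \cite{GLWX}, and periodic magnetohydrodynamic flows with large density variations \cite{QSWX}. Buoyancy plays no role in these results.

With gravity, Jiang--Jiang \cite{JJ} proved nonlinear instability for a class of Rayleigh--Taylor profiles of \eqref{NS}. On the stable side, the nonlinear results known to us concern incompressible models, such as the planar Boussinesq system \cite{DWZZ} and the Stokes-transport system \cite{DGL}. Even for those models, boundary layers form and density gradients can grow without bound \cite{DGL,KPY}. As far as we know, it has remained open whether \eqref{S} implies global existence and stability for \eqref{NS}.

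We answer this question. Our starting point is the work of Shou--Wu--Yao--Zhang \cite{SWYZ} on a different system, the two-fluid model with a common pressure. They take the pressure as the dissipative unknown and leave the densities undamped. They then close the highest-order estimate with an effective velocity, which solves an elliptic equation whose linear source is the acceleration. We carry this scheme over to \eqref{NS} and obtain the following.
\begin{itemize}
\item Under \eqref{S}, the rest state is nonlinearly stable, and the strong solutions near it are global and unique. Neither the gravity nor the stratification has to be small.
\item These solutions come to rest and approach hydrostatic balance, and the entropy of almost every particle has a finite limit.
\item If $\pi$ is smooth and \eqref{S} fails, arbitrarily small smooth perturbations of the velocity alone drive the gas a fixed distance away from the rest state.
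\end{itemize}

\subsection{Main results}
We write $\dot f=\partial_tf+u\cdot\nabla f$. A \emph{strong solution} on $[0,T]$ is a distributional solution of \eqref{NS}--\eqref{data} such that $\rho$ and $P$ lie between positive constants and
\begin{equation}\label{class}
\left\{
\begin{aligned}
&\rho\in C([0,T];L^2),\qquad P\in C([0,T];W^{1,6}),\\
&u\in C([0,T];H^2\cap H^1_0)\cap L^2(0,T;W^{2,6}),\\
&\dot u\in C([0,T];L^2)\cap L^2(0,T;H^1_0).
\end{aligned}
\right.
\end{equation}
It is \emph{global} if this holds for every $T$. A \emph{modulus} is a nondecreasing function $\omega\geq0$ on $[0,\infty)$ with $\omega(r)\to0$ as $r\to0$. The distance to the rest state is
\[
d(t)=\|(\rho-\bar\rho)(t)\|_{L^2}+\|(P-\bar P)(t)\|_{L^2}+\|u(t)\|_{L^2},\qquad d_0=d(0).
\]
For an arbitrary $M\geq1$ we consider data with $u_0\in H^2\cap H_0^1$ and
\begin{equation}\label{M}
M^{-1}\le\rho_0\le M,\qquad P_0\ge M^{-1},\qquad \|P_0\|_{W^{1,6}}+\|u_0\|_{H^2}\le M.
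\end{equation}

\begin{theorem}\label{Thm1}
Assume \eqref{S} and let $M\geq1$. There are constants $\var_0,c,C>0$ and a modulus $\omega$ such that, if \eqref{M} holds and $d_0\le\var_0$, then \eqref{NS}--\eqref{data} has a unique global strong solution. For all $t\geq0$,
\begin{gather}
0<\rho(t)\le C,\qquad \tfrac12\bar P\le P(t)\le2\bar P,\label{r1}\\
d(t)\le\omega(d_0),\qquad \int_0^\infty\|\nabla u\|_{L^2}^2\,d\tau\le Cd_0,\label{r2}\\
\|(P-\bar P)(t)\|_{W^{1,6}}+\|u(t)\|_{H^2}\le Ce^{-ct}\big(\|P_0-\bar P\|_{W^{1,6}}+\|u_0\|_{H^2}\big)+\omega(d_0).\label{r3}
\end{gather}
\end{theorem}

\begin{remark}
The function $\pi$ may be affine on intervals, which gives neutral layers, and it may have corners, which give density jumps. The initial density is only measurable. It may differ from $\bar\rho$ by a large amount on a small set, and its entropy need not be monotone. No condition is imposed on the entropy at the walls.
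\end{remark}

We next describe these solutions for large times. Let $X(t,\cdot)$ be the flow of $u$ issued from $t=0$, and let $s_0$ be the initial entropy.

\begin{theorem}\label{Thm2}
The solution given by Theorem \ref{Thm1} satisfies
\begin{equation}\label{limit}
\lim_{t\to\infty}\Big(\|u(t)\|_{H^1}+\|u(t)\|_{L^\infty}+\|(\nabla P+\rho\nabla\Phi)(t)\|_{H^{-1}}\Big)=0.
\end{equation}
Moreover, $s(t,X(t,\cdot))$ converges almost everywhere and in $L^1(\Omega)$ to the profile
\begin{equation}\label{profile}
s_\infty(y)=s_0(y)+(\gamma-1)\int_0^\infty\frac{Q(\nabla u)}{P}(t,X(t,y))\,dt,
\end{equation}
and $\|s_\infty-s_0\|_{L^1}\le Cd_0$.
\end{theorem}

Our last result shows that \eqref{S} cannot be weakened for smooth rest states.

\begin{theorem}\label{Thm3}
Suppose that $\pi\in C^\infty(I)$ is not convex. There are $\Lambda,\var_*,c_*>0$ and $\psi\in C_c^\infty(\Omega;\mathbb R^3)$ with the following property. For every $\delta\in(0,\var_*)$, the strong solution with data $(\bar\rho,\delta\psi,\bar P)$ exists up to the time $T_\delta=\Lambda^{-1}\log(\var_*/\delta)$, and $d(T_\delta)\ge c_*$.
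\end{theorem}

\begin{remark}
The main contribution is Theorem \ref{Thm1}. The proof of Theorem \ref{Thm3} follows a known route, used for \eqref{NS} in \cite{JJ}: the variational construction of a growing mode due to Guo--Tice \cite{GT}, followed by a bootstrap in the manner of Guo--Strauss \cite{GS}. We include it so that both halves of the criterion hold in one class of solutions and for one distance.
\end{remark}

\begin{remark}
Rest states are not isolated, so a return to $(\bar\rho,0,\bar P)$ cannot be expected. We do not prove that $(\rho,P)$ converges to a single rest state, nor a rate in \eqref{limit}, nor a lower bound for $\rho$ that is uniform in time.
\end{remark}

\subsection{Reformulation}
Set
\[
n=\rho-\bar\rho,\quad q=P-\bar P,\quad Z=P^{\frac1\gamma},\quad \sigma=\frac\rho Z=e^{-s/\gamma},\quad \Pi=\frac{\gamma}{\gamma-1}Z^{\gamma-1}.
\]
At the rest state, $\bar\Pi=\pi(\Phi)$ and $\bar\sigma=-\pi'(\Phi)$. From \eqref{NS} we get
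\begin{gather}
\cL u=\rho\dot u+\nabla q+n\nabla\Phi,\label{ell}\\
\dot Z+Z\dive u=\frac{Q(\nabla u)}{\Pi},\qquad \dot s=(\gamma-1)\frac{Q(\nabla u)}{P}.\label{Zs}
\end{gather}
In particular, $\sigma$ does not increase along particle paths.

We shall also use Lagrangian coordinates. Put $v=u\circ X$, $\cP=P\circ X$ and
\begin{equation}\label{XF}
X=y+\int_0^tv\,d\tau,\qquad F=\nabla X,\qquad E=(\nabla v)F^{-1},
\end{equation}
where $(\nabla v)_{ij}=\partial_jv_i$. Then $E=(\nabla u)\circ X$, $v_t=\dot u\circ X$ and $\rho\circ X=\rho_0/\det F$. By Piola's identity $\dive\cof F=0$, the system \eqref{NS} becomes
\begin{align}
&\rho_0v_t-\cL v=h,\label{L1}\\
&\cP_t+\gamma\cP\tr E=(\gamma-1)Q(E),\label{L2}
\end{align}
with
\begin{equation}\label{h}
h=\dive(\bG-\cP\cof F)-\rho_0(\nabla\Phi)\circ X,\qquad \bG=\bS(E)\cof F-\bS(\nabla v).
\end{equation}
The same formulas hold for the flow issued from any time $t_0$, with $\rho(t_0)$ in place of $\rho_0$.

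\subsection{Difficulties and strategies}
In \cite{DuM,SWYZ}, the derivatives of the undamped unknown are controlled by $\int_0^\infty\|\nabla u\|_{L^\infty}dt$. Under gravity we have no bound for this integral. The undamped unknown enters \eqref{ell} linearly, through $n\nabla\Phi$, and keeps forcing the flow. There is a second obstacle. The heating $Q(\nabla u)$ is not diffused, so a pointwise bound on the pressure calls for pointwise control of $\nabla u$. We must therefore estimate the pressure at a high level of regularity without ever differentiating the density.

For the dissipative components we use the effective velocity
\[
V=v-\cL^{-1}\nabla p,\qquad p=\cP-\bar P,
\]
where $\cL^{-1}$ carries the Dirichlet condition. Unknowns of this kind go back to Hoff \cite{Ho}, and this form appears in \cite{SWZ}. As in \cite{SWYZ}, the effective velocity solves an elliptic equation driven by the acceleration, and the acceleration solves a Lam\'e system of its own. Up to remainders, the structure is triangular:
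\[
\rho_0v_{tt}-\cL v_t\approx0,\qquad \cL V\approx\rho_0v_t,\qquad p_t+Kp\approx-\gamma\bar P\dive V.
\]
Here $K$ is a nonlocal operator of order zero, and $e^{-tK}$ decays on $W^{1,6}$. Only an upper bound of the density enters this chain. We show that all remainders, including buoyancy and heating, are small whenever the solution is close to the rest state at the level of the energy. The flow may become very distorted, so we restart the Lagrangian coordinates after each interval of a fixed length, as Mucha--Zaj\k{a}czkowski \cite{MZ} did for barotropic flows.

For the non-dissipative component we replace time integrability by a monotone quantity. (For the two-fluid model, time integrability was recently avoided in \cite{WWZ}, where a potential energy identity is used.) Our quantity is a form of the available energy of geophysical fluid dynamics; see Andrews \cite{An}. We write it with the Legendre transform of $\pi$, which covers neutral layers and jumps. It decreases in spite of the heating. Condition \eqref{S} is used only to ensure that it vanishes at the rest state.

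Section \ref{sec2} fixes the notation and studies $K$. Theorems \ref{Thm1}, \ref{Thm2} and \ref{Thm3} are proved in Sections \ref{sec3}, \ref{sec4} and \ref{sec5}. The appendix contains the linear facts that we use.

\section{Preliminaries}\label{sec2}

All constants and moduli may depend on $\Omega,\Phi,\pi,\gamma,\mu,\lambda$. We write $\|\cdot\|_r$ for the norm of $L^r(\Omega)$, and $L^a_T(Y)$ for $L^a(0,T;Y)$. For $w,w'\in H_0^1$ let
\[
D(w,w')=\int_\Omega\big(\mu\nabla w:\nabla w'+(\mu+\lambda)\dive w\dive w'\big)dx,\qquad D(w)=D(w,w).
\]
Then $D(w)=\int_\Omega Q(\nabla w)\,dx\ge c\|w\|_{H^1}^2$. We use the Gagliardo--Nirenberg and product inequalities
\begin{gather}
\|f\|_\infty\le C\|f\|_2^{1/4}\|f\|_{W^{1,6}}^{3/4},\label{GN}\\
\|fg\|_{W^{1,6}}\le C\big(\|f\|_\infty\|g\|_{W^{1,6}}+\|f\|_{W^{1,6}}\|g\|_\infty\big).\label{prod}
\end{gather}
Let $\bV_T=H^1(0,T;H_0^1)\cap L^2_T(W^{2,6})$, with the norm
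\[
\|v\|_{\bV_T}=\|v(0)\|_{H^1}+\|v_t\|_{L^2_T(H^1)}+\|v\|_{L^2_T(W^{2,6})}.
\]
By the Cauchy--Schwarz inequality and \eqref{GN},
\begin{equation}\label{theta}
\begin{gathered}
\|v\|_{L_T^\infty(H^1)}\le(1+\sqrt T)\|v\|_{\bV_T},\\
\|\nabla v\|_{L^2_T(L^\infty)}\le C\|\nabla v\|_{L^2_T(L^2)}^{1/4}\|v\|_{\bV_T}^{3/4}.
\end{gathered}
\end{equation}

The velocity of a strong solution belongs to $L^2_T(W^{2,6})$ and vanishes on $\partial\Omega$. Its flow therefore consists of $C^1$ diffeomorphisms of $\overline\Omega$ which, together with their inverses, are bounded in $W^{2,6}$. Composition with them preserves $L^r$, $H_0^1$, $W^{1,6}$ and $W^{2,6}$. Hence $v\in\bV_T$, and \eqref{XF}--\eqref{h} hold. In the other direction, let $v\in\bV_T$ and suppose that $|F-{\rm Id}|\le1/10$. Extending $v$ by zero outside $\Omega$, we see that \eqref{XF} defines diffeomorphisms of $\overline\Omega$ with $\det F\ge1/2$.

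The gradient $\nabla\bar P$ is only bounded. We therefore define
\[
\omega_0(r)=\sup_Y\|(\nabla\bar P)\circ Y-\nabla\bar P\|_6,
\]
where $Y$ runs over the $C^1$ diffeomorphisms of $\overline\Omega$ with $\det\nabla Y\ge1/2$ and $|Y(y)-y|\le r$. Since $C(\overline\Omega)$ is dense in $L^6$, $\omega_0$ is a modulus. If $\pi$ is smooth, then $\omega_0(r)\le Cr$.

Finally, we introduce the operator
\[
Kp=\gamma\bar P\Big(\dive\cL^{-1}\nabla p+\int_\Omega p\,dx\Big),
\]
which is bounded on $W^{1,6}$ by Lemma \ref{A1}.

\begin{lemma}\label{LK}
There are $C,c_0>0$ such that $\|e^{-tK}p\|_{W^{1,6}}\le Ce^{-c_0t}\|p\|_{W^{1,6}}$ for $t\geq0$.
\end{lemma}

\begin{proof}
The spectrum of $K$ is compact, so it suffices to invert $z+K$ on the complexified space when $\operatorname{Re}z\ge0$. Let $K_0=\gamma\bar P\dive\cL^{-1}\nabla$ and $w=\cL^{-1}\nabla p$. For $z\ne0$, the equation $(z+K_0)p=f$ is equivalent to
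\[
\cL w+\nabla(z^{-1}\gamma\bar P\dive w)=z^{-1}\nabla f,\qquad p=z^{-1}(f-\gamma\bar P\dive w).
\]
As $\operatorname{Re}z^{-1}\ge0$, Lemma \ref{A1}(i) shows that $z+K_0$ is invertible. By Lemma \ref{A1}(ii), the kernel of $K_0$ consists of the constants, and its range is $\{f:\int f/\bar P=0\}$. Since $K-K_0$ has rank one, $z+K$ is Fredholm of index zero whenever $\operatorname{Re}z\ge0$.

Suppose that $(z+K)p=0$. Multiply by the complex conjugate of $p/(\gamma\bar P)$, integrate, and take real parts. This gives
\[
\operatorname{Re}z\int_\Omega\frac{|p|^2}{\gamma\bar P}\,dx+D(\operatorname{Re}w)+D(\operatorname{Im}w)+\Big|\int_\Omega p\,dx\Big|^2=0.
\]
Thus $\nabla p=\cL w=0$ and $\int p=0$, so $p=0$.
\end{proof}

\section{Global existence: Proof of Theorem \ref{Thm1}}\label{sec3}

Let $J_t=(\max\{t-1,0\},t)$. We measure a strong solution with the functionals
\begin{align*}
\cN(t)&=\|q(t)\|_{W^{1,6}}+\|\sqrt\rho\,\dot u(t)\|_2,\\
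\ell(t)&=\sup_{0\le\tau\le t}\Big(\|n(\tau)\|_2+\|q(\tau)\|_2+\|\nabla u\|_{L^2(J_\tau;L^2)}\Big).
\end{align*}
Both are continuous in $t$. The main a priori estimate says that $\ell$ controls $\cN$. It does not require \eqref{S}.

\begin{proposition}\label{Prop}
Let $M\geq1$. There are $\var_1\in(0,1)$, $c,C>0$ and a modulus $\omega_1$ such that the following holds. If a strong solution on $[0,t]$ has data satisfying \eqref{M}, and $\ell(t)\le\var_1$, then \eqref{r1} holds on $[0,t]$ and
\begin{equation}\label{apriori}
\cN(t)+\|u(t)\|_{H^2}+\|\dot u\|_{L^2(J_t;H^1)}+\|u\|_{L^2(J_t;W^{2,6})}\le Ce^{-ct}\cN(0)+\omega_1(\ell(t)).
\end{equation}
If $\pi$ is smooth, one can take $\omega_1(r)=Cr^{1/4}$.
\end{proposition}

We prove it in Subsections \ref{s31} and \ref{s32}. Subsection \ref{s33} bounds $\ell$ under \eqref{S}.

\subsection{Estimates of the nonlinear terms}\label{s31}

\begin{lemma}\label{LN}
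Let $T\le T_1$ and $v\in\bV_T$. Define $X,F,E$ by \eqref{XF}, let $\cP$ solve \eqref{L2}, and define $h,\bG$ by \eqref{h}. Assume that
\[
|F-{\rm Id}|\le\tfrac1{10},\qquad \|v\|_{\bV_T}+\|\cP\|_{L^\infty_T(W^{1,6})}+\|\rho_0\|_\infty\le R.
\]
Then, with $\theta=\|\nabla v\|_{L^2_T(L^\infty)}$ and $C=C(R,T_1)$,
\begin{gather*}
\|X-y\|_{L^\infty_T(W^{1,\infty})}+\|\cP_t\|_{L^1_T(L^\infty)}+\|h_t\|_{L^2_T(H^{-1})}\le C\theta,\\
\|\bG\|_{L^2_T(W^{1,6})}+\|E-\nabla v\|_{L^2_T(W^{1,6})}+\|Q(E)\|_{L^1_T(W^{1,6})}\le C\theta.
\end{gather*}
\end{lemma}

\begin{proof}
We have $\theta\le C$ and $\|F\|_{L^\infty_T(W^{1,6})}\le C$. Since $v$ vanishes on $\partial\Omega$, we also have $\|v\|_\infty\le C\|\nabla v\|_\infty$, which gives the bound on $X-y$.

The entries of $\bG$ and $E-\nabla v$ are sums of terms $a(F)\partial_jv_i$, with $a$ smooth and $a({\rm Id})=0$. By \eqref{prod},
\begin{align*}
\|\bG\|_{W^{1,6}}+\|E-\nabla v\|_{W^{1,6}}&\le C\big(\theta\|v\|_{W^{2,6}}+\|\nabla v\|_\infty\big),\\
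\|Q(E)\|_{W^{1,6}}&\le C\|\nabla v\|_\infty\|v\|_{W^{2,6}}.
\end{align*}
This proves the second line. Next, \eqref{L2} and $F_t=\nabla v$ imply
\[
|\cP_t|+|(\cP\cof F)_t|\le C(|\nabla v|+|\nabla v|^2),\qquad |\bG_t|\le C(\theta|\nabla v_t|+|\nabla v|^2).
\]
The bound on $\cP_t$ follows. Finally,
\[
h_t=\dive\big(\bG_t-(\cP\cof F)_t\big)-\rho_0\big((\nabla^2\Phi)\circ X\big)v,
\]
and $\||\nabla v|^2\|_{L^2_T(L^2)}\le\theta\|\nabla v\|_{L^\infty_T(L^2)}\le C\theta$ by \eqref{theta}.
\end{proof}

\subs{}
\subsection{Estimates for the dissipative components}\label{s32}

\begin{lemma}\label{Lstep}
Let $M_*,N_*\ge1$. There are $C_1\geq 1$ and $\beta>0$, depending only on $M_*$, with the following property. For each $T\ge1$ there are $\var_T>0$ and a modulus $\omega_T$ such that, if a strong solution satisfies
\[
\rho(t_0)\le M_*,\qquad \cN(t_0)\le N_*,\qquad t_0\le t\le t_0+T,\qquad \ell(t)\le\var_T,
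\]
then
\begin{gather}
\cN(t)\le C_1e^{-\beta(t-t_0)}\cN(t_0)+\omega_T(\ell(t)),\label{step1}\\
\|\dot u\|_{L^2(t_0,t;H^1)}+\|u\|_{L^2(t_0,t;W^{2,6})}\le C_1\cN(t_0)+\omega_T(\ell(t)).\label{step2}
\end{gather}
If $\pi$ is smooth, $\omega_T(r)$ can be taken to be a multiple of $r^{1/4}$.
\end{lemma}

\begin{proof}
Write $\ell=\ell(t)\le1$ and $\cN_0=\cN(t_0)$. We use the flow issued from $t_0$ and shift time so that $t_0=0$. Let $p=\cP-\bar P$. Suppose that for some $t'\le t$ and some $R$,
\begin{equation}\label{boot}
\|v\|_{\bV_{t'}}+\|p\|_{L^\infty_{t'}(W^{1,6})}\le R,\qquad \|F-{\rm Id}\|_{L^\infty_{t'}(L^\infty)}\le\tfrac1{10}.
\end{equation}
In this proof, the constants $C$ depend only on $M_*$. The constants in $O(\cdot)$ may also depend on $R$, $T$ and $N_*$.

\emph{Step 1: the remainders.} A change of variables gives $\|\nabla v\|_{L^2_{t'}(L^2)}=O(\ell)$. By \eqref{theta}, Lemma \ref{LN} applies with $\theta=O(\ell^{1/4})$. Inequality \eqref{GN} gives $\|p(0)\|_\infty=O(\ell^{1/4})$, and the bound on $\cP_t$ then yields
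\begin{equation}\label{pinf}
\|p\|_{L^\infty_{t'}(L^\infty)}=O(\ell^{1/4}).
\end{equation}
Interpolation between $L^2$ and $L^\infty$ gives $\|\rho_0-\bar\rho\|_6=O(\ell^{1/3})$. Using $\nabla\bar P=-\bar\rho\nabla\Phi$, we rewrite \eqref{L1}--\eqref{L2} as
\[
\rho_0v_t-\cL v+\nabla p=r_1,\qquad p_t+\gamma\bar P\dive v=r_2,
\]
where
\begin{align*}
r_1&=\dive\bG-(\cof F-{\rm Id})\nabla\cP-(\rho_0-\bar\rho)\nabla\Phi-\rho_0\big((\nabla\Phi)\circ X-\nabla\Phi\big),\\
r_2&=-\gamma p\tr E-\gamma\bar P\tr(E-\nabla v)+(\gamma-1)Q(E).
\end{align*}
Lemma \ref{LN}, \eqref{prod} and \eqref{pinf} show that
\begin{equation}\label{rem}
\|r_1\|_{L^2_{t'}(L^6)}+\|r_2\|_{L^1_{t'}(W^{1,6})}+\|h_t\|_{L^2_{t'}(H^{-1})}=O(\ell^{1/4}).
\end{equation}

\emph{Step 2: the acceleration and the effective velocity.} Let $\beta=\min\{\beta_0,c_0/2\}$, with $\beta_0$ from Lemma \ref{A2} and $c_0$ from Lemma \ref{LK}. Lemma \ref{A2} and \eqref{rem} give
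\begin{equation}\label{acc}
\sup_{\tau\le t'}e^{\beta\tau}\|\sqrt{\rho_0}\,v_t(\tau)\|_2+\|e^{\beta\tau}v_t\|_{L^2_{t'}(H^1)}\le C\cN_0+O(\ell^{1/4}).
\end{equation}
The effective velocity $V=v-\cL^{-1}\nabla p$ vanishes on $\partial\Omega$ and solves $\cL V=\rho_0v_t-r_1$. Since $H^1\hookrightarrow L^6$, Lemma \ref{A1} implies
\begin{equation}\label{Veff}
\|e^{\beta\tau}V\|_{L^2_{t'}(W^{2,6})}\le C\cN_0+O(\ell^{1/4}).
\end{equation}

\emph{Step 3: the pressure.} The equation for $p$ takes the form
\[
p_t+Kp=-\gamma\bar P\dive V+r_2+\gamma\bar P\int_\Omega p\,dy.
\]
The last two terms are $O(\ell^{1/4})$ in $L^1_{t'}(W^{1,6})$. By Lemma \ref{LK}, \eqref{Veff} and the Cauchy--Schwarz inequality, for $\tau\le t'$,
\begin{equation}\label{pest}
\begin{aligned}
\|p(\tau)\|_{W^{1,6}}&\le Ce^{-2\beta\tau}\cN_0+C\int_0^\tau e^{-2\beta(\tau-\tau')}\|V(\tau')\|_{W^{2,6}}\,d\tau'+O(\ell^{1/4})\\
&\le Ce^{-\beta\tau}\cN_0+O(\ell^{1/4}).
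\end{aligned}
\end{equation}

\emph{Step 4: conclusion.} Equation \eqref{ell} gives $\|v(0)\|_{H^1}\le C(\cN_0+\ell)$. Combining this with \eqref{acc}--\eqref{pest} and $v=V+\cL^{-1}\nabla p$, we obtain
\[
\|v\|_{\bV_{t'}}+\|p\|_{L^\infty_{t'}(W^{1,6})}\le C_2\cN_0+O(\ell^{1/4}),\qquad \|F-{\rm Id}\|_{L^\infty_{t'}(L^\infty)}=O(\ell^{1/4}).
\]
Here $C_2$ depends only on $M_*$, and at $t'=0$ these bounds hold without assuming \eqref{boot}. Take $R=C_2N_*+2$, and then take $\var_T$ so small that both $O(\ell^{1/4})$ terms are at most $1/20$. By continuity, \eqref{boot} holds with $t'=t$.

It remains to return to Eulerian variables. We have $q\circ X=p-(\bar P\circ X-\bar P)$, and hence
\[
\|q\|_{W^{1,6}}\le C\|p\|_{W^{1,6}}+O(\ell^{1/4})+C\omega_0\big(O(\ell^{1/4})\big).
\]
Also $\|\sqrt\rho\,\dot u\|_2=\|\sqrt{\rho_0}\,v_t\|_2$ and $\|\dot u\|_{H^1}\le C\|v_t\|_{H^1}$. Finally, Lemma \ref{LN} gives
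\[
\|u\|_{L^2_t(W^{2,6})}\le C\|E\|_{L^2_t(W^{1,6})}\le C\|v\|_{L^2_t(W^{2,6})}+O(\ell^{1/4}).
\]
Estimates \eqref{step1} and \eqref{step2} follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop}]
By \eqref{M} and \eqref{ell},
\begin{equation}\label{N0}
\cN(0)\le C\big(\|q(0)\|_{W^{1,6}}+\|u_0\|_{H^2}+\|n(0)\|_2\big)\le N_*
\end{equation}
for some $N_*=N_*(M)\ge1$. As $\sigma$ does not increase along paths, $\sigma\le M^{1+1/\gamma}$ at all times. Hence there is $M_*=M_*(M)\geq1$ such that $P\le2\bar P$ implies $\rho\le M_*$.

Take $C_1$ and $\beta$ from Lemma \ref{Lstep}, and fix $T\ge1$ with $C_1e^{-\beta T}\le1/2$. Choose $\var_1\le\var_T$ such that $\omega_T(\var_1)\le N_*/2$. By \eqref{GN}, we may decrease $\var_1$ so that
\[
\cN(\tau)\le(C_1+1)N_*\ \text{ and }\ \ell(\tau)\le\var_1\quad\Longrightarrow\quad \tfrac12\bar P\le P(\tau)\le2\bar P,\quad \rho(\tau)\le M_*.
\]
Applying \eqref{step1} with $t_0=0,T,2T,\dots$, we find by induction that, for $kT\le t$,
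\[
\cN(kT)\le N_*,\qquad \cN(kT)\le2^{-k}\cN(0)+2\omega_T(\ell(t)).
\]
At intermediate times, \eqref{step1} gives $\cN\le(C_1+1)N_*$, which proves \eqref{r1}. The set $J_t$ meets at most two of the intervals $(kT,(k+1)T)$, and $\|u\|_{H^2}\le C(\cN+\ell)$ by \eqref{ell}. Thus \eqref{apriori} follows from \eqref{step1} and \eqref{step2}.
\end{proof}

\subsection{The non-dissipative component}\label{s33}

\begin{lemma}\label{LE}
Assume \eqref{S} and \eqref{M}. There are a constant $C$ and a modulus $\omega_2$, depending on $M$, such that every strong solution satisfying \eqref{r1} on $[0,t]$ obeys
\[
\|\sqrt\rho\,u(t)\|_2^2+\|q(t)\|_2^2+\int_0^t\|\nabla u\|_2^2\,d\tau\le Cd_0,\qquad \ell(t)\le\omega_2(d_0).
\]
\end{lemma}

\begin{proof}
For $\sigma\in\mathbb R$ let $\mathcal C(\sigma)=\max_{\phi\in I}(-\sigma\phi-\pi(\phi))$. This function is convex and Lipschitz. Define
\[
\cE(t)=\int_\Omega\Big(\frac12\rho|u|^2+\frac{P}{\gamma-1}+\rho\Phi+Z\mathcal C(\sigma)+\bar P\Big)dx.
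\]

\emph{Step 1: monotonicity.} The first three terms form the total energy, which is conserved by \eqref{NS}. For the fourth term, put $m=(Z\circ X)\det F$, where the flow is issued from $t=0$. Then $\sigma\circ X=\rho_0/m$, so
\[
\int_\Omega Z\mathcal C(\sigma)\,dx=\int_\Omega\max_{\phi\in I}\big(-\rho_0\phi-m\,\pi(\phi)\big)\,dy.
\]
By \eqref{Zs}, $m_t=\big((Q(\nabla u)/\Pi)\circ X\big)\det F\ge0$. When $m$ increases by $a\geq0$, the maximum decreases by at least $a\min_I\pi$. Therefore
\begin{equation}\label{mono}
\cE(t)+\min_I\pi\int_0^t\!\!\int_\Omega\frac{Q(\nabla u)}{\Pi}\,dx\,d\tau\le\cE(0).
\end{equation}

\emph{Step 2: positivity.} Since $\rho=\sigma Z$, we can write
\[
\cE=\int_\Omega\Big(\frac12\rho|u|^2+H+Z\mathcal A(\sigma,x)\Big)dx,
\]
where
\[
H=\frac{Z^\gamma-\bar Z^\gamma-\gamma\bar Z^{\gamma-1}(Z-\bar Z)}{\gamma-1},\qquad
\mathcal A(\sigma,x)=\mathcal C(\sigma)+\sigma\Phi(x)+\pi(\Phi(x)).
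\]
Under \eqref{r1}, $cq^2\le H\le Cq^2$. By the definition of $\mathcal C$, we have $\mathcal A\ge0$, with equality exactly when $\Phi(x)$ maximizes $\phi\mapsto-\sigma\phi-\pi(\phi)$ on $I$.

Because $\nabla\Phi\neq0$ almost everywhere, the preimage under $\Phi$ of a null set is null. So for almost every $x$, the value $\Phi(x)$ is an interior point of $I$ at which $\pi$ is differentiable. By \eqref{S}, the function being maximized is concave. Hence, for such $x$,
\begin{equation}\label{zero}
\mathcal A(\sigma,x)=0\quad\Longleftrightarrow\quad\sigma=-\pi'(\Phi(x))=\bar\sigma(x).
\end{equation}
In particular, $Z\mathcal A\le CZ|\sigma-\bar\sigma|\le C(|n|+|q|)$. As $d_0$ is bounded by \eqref{M}, it follows that $\cE(0)\le Cd_0$. Now \eqref{mono} and \eqref{r1} give the first assertion, together with $\int_\Omega\mathcal A(\sigma(t,x),x)\,dx\le Cd_0$.

\emph{Step 3: the density.} For $\kappa>0$ let $a_\kappa(x)=\min_\pm\mathcal A(\bar\sigma(x)\pm\kappa,x)$. By \eqref{zero}, $a_\kappa>0$ almost everywhere. By convexity in $\sigma$, we have $\mathcal A\ge a_\kappa$ wherever $|\sigma-\bar\sigma|\ge\kappa$. Chebyshev's inequality yields
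\[
|\{|\sigma(t)-\bar\sigma|\ge\kappa\}|\le|\{a_\kappa\le\sqrt{d_0}\}|+C\sqrt{d_0}.
\]
Since $\sigma$ is bounded,
\[
\|\sigma(t)-\bar\sigma\|_2^2\le C\inf_{\kappa>0}\Big(\kappa^2+|\{a_\kappa\le\sqrt{d_0}\}|\Big)+C\sqrt{d_0}.
\]
The right-hand side is a modulus evaluated at $d_0$, and this modulus does not depend on the solution. As $|n|\le C(|\sigma-\bar\sigma|+|q|)$, the bound on $\ell(t)$ follows.
\end{proof}

\subsection{Global existence}
For densities in $W^{1,6}$, a local theory is given in \cite{CK}. We need it for bounded densities, with a lifespan that does not depend on their infimum. We give a proof, using Lagrangian coordinates in the spirit of \cite{DaM}.

\begin{lemma}\label{Lloc}
Let $\rho_0\in L^\infty$ and $P_0\in W^{1,6}$ have positive infima, and let $u_0\in H^2\cap H_0^1$. Suppose that
\[
\|\rho_0\|_\infty+\|P_0\|_{W^{1,6}}+\|\rho_0^{-1/2}(\cL u_0-\nabla P_0-\rho_0\nabla\Phi)\|_2\le B.
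\]
Then there is a strong solution on $[0,T]$, where $T>0$ depends only on $B$.
\end{lemma}

\begin{proof}
Lemma \ref{A1} gives $\|u_0\|_{H^2}\le C(B)$. For $T\le1$ consider the closed set
\[
\mathcal B=\{v\in\bV_T:\ v(0)=u_0,\ \|v\|_{\bV_T}\le R\}.
\]
If $R$ is large in terms of $B$, this set is not empty: apply Lemma \ref{A2} with the time-independent force $h_0=-\nabla P_0-\rho_0\nabla\Phi$. Every $w\in\bV_T$ satisfies, by \eqref{theta},
\begin{equation}\label{short}
\|w\|_{L^1_T(W^{2,6})}+\|\nabla w\|_{L^2_T(L^\infty)}\le CT^{1/8}\|w\|_{\bV_T}.
\end{equation}
Thus $|F-{\rm Id}|\le1/10$ for $v\in\mathcal B$ if $T$ is small.

Given $v\in\mathcal B$, solve \eqref{L2} with $\cP(0)=P_0$. This is a linear differential equation in the algebra $W^{1,6}$, with coefficients that are integrable in time. Gr\"onwall's lemma gives $\|\cP\|_{L^\infty_T(W^{1,6})}\le C(B,R)$. Define $h$ by \eqref{h}. Then $h(0)=h_0$, and Lemma \ref{LN} and \eqref{short} imply
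\[
\|h\|_{L^2_T(L^6)}+\|h_t\|_{L^2_T(H^{-1})}\le C(B,R)T^{1/8}.
\]
Let $\Psi(v)$ be the solution from Lemma \ref{A2} with this force and the datum $u_0$. It satisfies $\|\Psi(v)\|_{\bV_T}\le C(B)+C(B,R)T^{1/8}$. Hence $\Psi$ maps $\mathcal B$ into itself for $R=R(B)$ large and $T$ small.

Let $v,v'\in\mathcal B$. We mark differences by a tilde, set $b=|\nabla v|+|\nabla v'|$, and let $C$ depend on $B$ and $R$. From \eqref{prod} and \eqref{L2} we obtain
\begin{align*}
\|\tilde E\|_\infty&\le C\big(\|\nabla\tilde v\|_\infty+\|\tilde F\|_\infty\|b\|_\infty\big),\\
\|\tilde E-\nabla\tilde v\|_{W^{1,6}}+\|\tilde\bG\|_{W^{1,6}}&\le C\big(\|F-{\rm Id}\|_{W^{1,6}}\|\tilde v\|_{W^{2,6}}+\|\tilde F\|_{W^{1,6}}\|v'\|_{W^{2,6}}\big),\\
\|Q(E)-Q(E')\|_{W^{1,6}}&\le C\big(\|b\|_\infty\|\tilde E\|_{W^{1,6}}+\|E+E'\|_{W^{1,6}}\|\tilde E\|_\infty\big),
\end{align*}
and, pointwise,
\begin{multline*}
|\tilde\bG_t|+|(\cP\cof F-\cP'\cof F')_t|\\
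\le C\Big(|F-{\rm Id}||\nabla\tilde v_t|+|\tilde F||\nabla v'_t|+(1+b)|\nabla\tilde v|+(b+b^2)(|\tilde F|+|\tilde\cP|)\Big).
\end{multline*}
Apply \eqref{short} to $v$, $v'$ and $\tilde v$. The first three inequalities and Gr\"onwall's lemma give $\|\tilde\cP\|_{L^\infty_T(W^{1,6})}\le CT^{1/8}\|\tilde v\|_{\bV_T}$. Since $b$ is bounded in $L^\infty_T(L^2)\cap L^2_T(L^\infty)$, we then get
\[
\|\tilde h\|_{L^2_T(L^6)}+\|\tilde h_t\|_{L^2_T(H^{-1})}\le CT^{1/8}\|\tilde v\|_{\bV_T}.
\]
As $\tilde h(0)=0$, Lemma \ref{A2} yields
\begin{equation}\label{contr}
\|\Psi(v)-\Psi(v')\|_{\bV_T}\le C(B,R)T^{1/8}\|v-v'\|_{\bV_T}.
\end{equation}

For small $T$, the map $\Psi$ therefore has a fixed point $v$. The corresponding $\cP$ has a positive infimum, because $Q\geq0$. The triple
\[
(\rho,u,P)=\Big(\frac{\rho_0}{\det F},v,\cP\Big)\circ X^{-1}
\]
solves \eqref{NS} and has the regularity \eqref{class}. The continuity of $u$ in $H^2$ follows from \eqref{ell} and the other properties in \eqref{class}.
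\end{proof}

We can now prove the existence part of Theorem \ref{Thm1}. Uniqueness is shown in the next subsection, so there is a maximal strong solution, defined on some interval $[0,T^*)$. Choose $\var_0\le\var_1/2$ with $\omega_2(\var_0)\le\var_1/2$. Then $\ell(0)\le\var_1/2$. As long as $\ell(t)\le\var_1$, Proposition \ref{Prop} gives \eqref{r1}, and Lemma \ref{LE} then gives $\ell(t)\le\var_1/2$. By continuity, $\ell\le\omega_2(d_0)$ on $[0,T^*)$.

Consequently $\|\rho\|_\infty+\cN$ is bounded on $[0,T^*)$. Lemma \ref{Lloc} applies from every time in this interval with the same lifespan, so $T^*=\infty$. Estimate \eqref{r3} follows from \eqref{apriori} and \eqref{N0}. Lastly, \eqref{r2} follows from Lemma \ref{LE} and
\[
\int_\Omega\bar\rho|u|^2dx\le\|\sqrt\rho\,u\|_2^2+\|n\|_2\|u\|_4^2\le C\big(d_0+\omega_2(d_0)\big).
\]

\subsection{Uniqueness}
Suppose that two strong solutions agree at a time $t_0$. Write each in its own Lagrangian coordinates issued from $t_0$. For $R$ large and $T$ small, both velocities belong to $\mathcal B$ and are fixed points of $\Psi$. By \eqref{contr} they coincide, after decreasing $T$. So do the flows, the pressures and the densities. Thus the solutions agree on $[t_0,t_0+T]$. The set of times at which they agree is closed, so they agree on their common interval of existence. This completes the proof of Theorem \ref{Thm1}. \hfill$\Box$

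\section{Large-time behavior: Proof of Theorem \ref{Thm2}}\label{sec4}

By \eqref{r2}, $\|u\|_{L^2(J_t;L^2)}\to0$. By \eqref{apriori}, $u$ is bounded in $H^2$, and $u_t=\dot u-u\cdot\nabla u$ is bounded in $L^2(J_t;L^2)$ uniformly in $t$. For $t\geq1$,
\[
\|u(t)\|_2^2\le\|u\|_{L^2(J_t;L^2)}^2+2\|u\|_{L^2(J_t;L^2)}\|u_t\|_{L^2(J_t;L^2)}\longrightarrow0.
\]
Interpolation shows that $u(t)\to0$ in $W^{1,4}$, hence in $H^1$ and in $L^\infty$.

Let $G=\nabla P+\rho\nabla\Phi$. The equations for $\rho$ and $P$, together with \eqref{r1} and \eqref{r3}, give
\[
\|G_t\|_{H^{-1}}\le C\big(\|P_t\|_2+\|\rho u\|_2\big)\le C\big(\|u\|_{H^1}+\|\nabla u\|_4^2\big)\longrightarrow0.
\]
The momentum equation gives
\[
\int_{t-1}^tG\,d\tau=(\rho u)(t-1)-(\rho u)(t)+\int_{t-1}^t\big(\cL u-\dive(\rho u\otimes u)\big)d\tau,
\]
which tends to zero in $H^{-1}$. Hence $G(t)\to0$ in $H^{-1}$, and \eqref{limit} is proved.

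By \eqref{Zs}, $s(t,X(t,y))$ increases to the value \eqref{profile}. Using the conservation of mass, \eqref{r1} and \eqref{r2}, we find
\[
\int_\Omega\rho_0(s_\infty-s_0)\,dy=(\gamma-1)\int_0^\infty\!\!\int_\Omega\frac{\rho\,Q(\nabla u)}{P}\,dx\,dt\le Cd_0.
\]
Since $\rho_0\ge M^{-1}$, monotone convergence finishes the proof. \hfill$\Box$

\section{Instability: Proof of Theorem \ref{Thm3}}\label{sec5}

In this section $\pi$ is smooth and not convex.

\subsection{The fastest growing mode}
For $\xi\in H^1_0$ define
\[
q_\xi=-\gamma\bar P\dive\xi-\xi\cdot\nabla\bar P,\qquad n_\xi=-\dive(\bar\rho\xi),\qquad \cW\xi=\nabla q_\xi+n_\xi\nabla\Phi.
\]
From $\bar\rho=-\pi'(\Phi)\bar Z$ we get
\[
q_\xi=-\frac{\gamma\bar P}{\bar Z}\dive(\bar Z\xi),\qquad n_\xi=\frac{\bar\rho}{\gamma\bar P}q_\xi+\bar Z\pi''(\Phi)\,\xi\cdot\nabla\Phi.
\]
An integration by parts shows that $\cW$ is associated with the symmetric form
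\[
W(\xi,\xi')=\langle\cW\xi,\xi'\rangle=\int_\Omega\Big(\frac{q_\xi q_{\xi'}}{\gamma\bar P}+\bar Z\pi''(\Phi)(\xi\cdot\nabla\Phi)(\xi'\cdot\nabla\Phi)\Big)dx.
\]

\begin{lemma}\label{Lmode}
There are $\Lambda>0$ and a nonzero $\varphi\in C^\infty(\overline\Omega)\cap H_0^1$ such that
\begin{gather}
\Lambda^2\int_\Omega\bar\rho|\xi|^2dx+\Lambda D(\xi)+W(\xi,\xi)\ge0\quad\text{for all }\xi\in H_0^1,\label{pos}\\
\Lambda^2\bar\rho\varphi-\Lambda\cL\varphi+\cW\varphi=0.\label{mode}
\end{gather}
\end{lemma}

\begin{proof}
There is a ball in $\Omega$ on which $\pi''(\Phi)<0$ and $\nabla\Phi\ne0$. Choose a smooth field $\xi$ supported in it, with $\dive(\bar Z\xi)=0$ and $\xi\cdot\nabla\Phi\not\equiv0$. Then $q_\xi=0$ and $W(\xi,\xi)<0$. For $a>0$ set
\[
e(a)=\inf\Big\{aD(\xi)+W(\xi,\xi):\ \xi\in H^1_0,\ \int_\Omega\bar\rho|\xi|^2dx=1\Big\}.
\]
This function is concave and bounded below, hence continuous. The quantity $a^2+e(a)$ is negative for small $a$ and positive for large $a$. Let $\Lambda$ be one of its zeros; this gives \eqref{pos}. By Rellich's theorem and weak lower semicontinuity, the infimum $e(\Lambda)$ is attained at some $\varphi$. Its Euler--Lagrange equation is \eqref{mode}, a strongly elliptic system with smooth coefficients. Hence $\varphi$ is smooth.
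\end{proof}

\subsection{The upper bound}
Fix $\psi\in C_c^\infty(\Omega;\mathbb R^3)$ with $\Lambda\int\bar\rho\,\psi\cdot\varphi\,dx=1$. For $0<\delta\le1$, the data $(\bar\rho,\delta\psi,\bar P)$ satisfy \eqref{M} with a fixed $M$, and $\cN(0)\le C\delta$. Put $\var(t)=\delta e^{\Lambda t}$.

\begin{lemma}\label{Lup}
There are $A\geq1$ and $\var_2\in(0,\var_1/A]$, independent of $\delta$, such that the strong solution exists and satisfies $\ell(t)\le A\var(t)$ as long as $\var(t)\le\var_2$.
\end{lemma}

\begin{proof}
Suppose that $\ell\le A\var$ and $\var\le\var_2$ on $[0,t_1]$, where $A\geq1$ and $A\var_2\le\var_1$. Below, $t\le t_1$, and the constants are independent of $A$, $\delta$ and $t_1$. By Proposition \ref{Prop}, the left-hand side of \eqref{apriori} is at most $C(A\var(t))^{1/4}$.

The equations for $n$ and $q$ read
\begin{equation}\label{nq}
\partial_tn=n_u-\dive(nu),\qquad \partial_tq=q_u+r,
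\end{equation}
where $r=-u\cdot\nabla q-\gamma q\dive u+(\gamma-1)Q(\nabla u)$. Let $\xi(t,x)=\int_0^tu(\tau,x)\,d\tau$. Integrating \eqref{nq} in time and inserting the result in \eqref{ell}, we get
\[
\bar\rho\xi_{tt}-\cL\xi_t+\cW\xi=f,
\]
with
\[
f=-n\dot u-\bar\rho u\cdot\nabla u-\nabla\int_0^tr\,d\tau+\nabla\Phi\,\dive\int_0^tnu\,d\tau.
\]
The Sobolev embeddings give
\begin{gather*}
\|n\dot u\|_{H^{-1}}\le C\|n\|_2\|\dot u\|_{H^1},\qquad \|u\cdot\nabla u\|_2+\|nu\|_2\le C\big(\|\nabla u\|_2+\|n\|_2\big)\|u\|_{H^2},\\
\|r\|_2\le C\|\nabla u\|_2\big(\|q\|_{W^{1,6}}+\|u\|_{W^{2,6}}\big).
\end{gather*}
Each product has one factor controlled by $\ell$ and one controlled by \eqref{apriori}. Splitting the time integrals into unit intervals and summing a geometric series, we obtain $\|f\|_{L^2(J_t;H^{-1})}\le C(A\var(t))^{5/4}$. In the same way, $f_\Lambda=e^{-\Lambda t}f$ satisfies
\[
\|f_\Lambda\|_{L^1_t(H^{-1})}+\|f_\Lambda\|_{L^2_t(H^{-1})}\le C\delta A^{5/4}\var_2^{1/4}.
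\]
Set $\Gamma=1+A^{5/4}\var_2^{1/4}$.

The field $\zeta=e^{-\Lambda t}\xi$ has data $\zeta(0)=0$ and $\zeta_t(0)=\delta\psi$, and it solves
\[
\bar\rho\zeta_{tt}+(2\Lambda\bar\rho-\cL)\zeta_t+(\Lambda^2\bar\rho-\Lambda\cL+\cW)\zeta=f_\Lambda.
\]
Testing with $\zeta_t$ and using \eqref{pos}, we find
\[
\|\zeta_t\|_{L^\infty_t(L^2)}+\|\zeta_t\|_{L^2_t(H^1)}\le C\Gamma\delta.
\]
Testing with $\zeta$ and using \eqref{pos} again, we find
\[
\frac12D(\zeta(t))\le\Big|\int_\Omega\bar\rho\,\zeta_t(t)\cdot\zeta(t)\,dx\Big|+\int_0^t\!\!\int_\Omega\bar\rho|\zeta_t|^2dx\,d\tau+\|f_\Lambda\|_{L^1_t(H^{-1})}\|\zeta\|_{L^\infty_t(H^1)}.
\]
Hence $\|\zeta\|_{L^\infty_t(H^1)}\le C\Gamma\delta$. Since $u=e^{\Lambda t}(\zeta_t+\Lambda\zeta)$, it follows that
\[
\|\nabla u\|_{L^2(J_t;L^2)}\le C\Gamma\var(t).
\]
By \eqref{r1}, $n$ and $q$ are bounded. Therefore \eqref{nq} implies
\[
\frac d{dt}\big(\|n\|_2^2+\|q\|_2^2\big)\le C\big(\|n\|_2+\|q\|_2\big)\|\nabla u\|_2+C\|\nabla u\|_2^2.
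\]
As $n(0)=q(0)=0$, we conclude that $\ell(t)\le C_3\Gamma\var(t)$ for some $C_3\geq1$.

Take $A=3C_3$, and then $\var_2\le\var_1/A$ so small that $\Gamma\le2$. This improves $\ell\le A\var$ to $\ell\le\frac23A\var$. Since $\ell(0)=0$, the bound persists by continuity. Proposition \ref{Prop} and Lemma \ref{Lloc} continue the solution until $\var(t)=\var_2$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm3}}
Define
\[
\mathcal I(t)=\int_\Omega\big(\Lambda\rho u\cdot\varphi+q\dive\varphi-n\,\varphi\cdot\nabla\Phi\big)dx.
\]
Then $\mathcal I(0)=\delta$ and $|\mathcal I(t)|\le Cd(t)$. By \eqref{mode},
\[
\Lambda D(u,\varphi)+W(u,\varphi)=-\Lambda^2\int_\Omega\bar\rho\,u\cdot\varphi\,dx.
\]
Together with \eqref{ell} and \eqref{nq}, this gives
\[
\mathcal I'-\Lambda\mathcal I=\int_\Omega\Big(\Lambda\rho\,u\otimes u:\nabla\varphi-\Lambda^2n\,u\cdot\varphi+r\dive\varphi-n\,u\cdot\nabla(\varphi\cdot\nabla\Phi)\Big)dx.
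\]
In the term $u\cdot\nabla q$ of $r$, integrate by parts. As $\varphi$ is smooth, we obtain
\[
|\mathcal I'-\Lambda\mathcal I|\le C\big(\|n\|_2^2+\|q\|_2^2+\|\nabla u\|_2^2\big).
\]
Lemma \ref{Lup} now yields $|\mathcal I(t)-\var(t)|\le C_4\var(t)^2$ whenever $\var(t)\le\var_2$. Let $\var_*=\min\{\var_2,1/(2C_4)\}$. At the time $T_\delta$ we have $\var(T_\delta)=\var_*$, and so $Cd(T_\delta)\ge\mathcal I(T_\delta)\ge\var_*/2$. \hfill$\Box$

\appendix
\section{Technical lemmas}

The first lemma is classical. Part (i) combines the Lax--Milgram theorem with the regularity theory for strongly elliptic systems \cite{ADN}. Part (ii) is Cattabriga's theorem \cite{Ca} for the Stokes system, applied with the pressure $p-(\mu+\lambda)f$.

\begin{lemma}\label{A1}
{\rm(i)} Let $a\in W^{1,\infty}(\Omega;\mathbb C)$ with $\operatorname{Re}a\ge0$, and let $r\in\{2,6\}$. Then $w\mapsto\cL w+\nabla(a\dive w)$ is an isomorphism from $W^{2,r}\cap H_0^1$ onto $L^r$.

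{\rm(ii)} For every $f\in W^{1,6}$ with $\int f=0$, there is a unique pair $(w,p)\in(W^{2,6}\cap H_0^1)\times W^{1,6}$ such that $\cL w=\nabla p$, $\dive w=f$ and $\int p=0$.
\end{lemma}

The second lemma concerns the Lam\'e system with a rough density.

\begin{lemma}\label{A2}
Let $\rho_0\le M_*$ be measurable with a positive infimum, and let $v_0\in H^2\cap H^1_0$. Let $h\in L^2_T(L^6)$ satisfy $h_t\in L^2_T(H^{-1})$ and $h(0)\in L^2$. Then the problem
\[
\rho_0v_t-\cL v=h,\qquad v(0)=v_0,
\]
has a unique solution $v\in\bV_T$, and $v_t\in C([0,T];L^2)$. There are $\beta_0,C>0$, depending only on $M_*$, such that for $0\le\beta\le\beta_0$,
\begin{gather*}
\begin{aligned}
\sup_{t\le T}e^{\beta t}\|\sqrt{\rho_0}\,v_t(t)\|_2&+\|e^{\beta t}v_t\|_{L^2_T(H^1)}\\
&\le C\big(\|\rho_0^{-1/2}(\cL v_0+h(0))\|_2+\|e^{\beta t}h_t\|_{L^2_T(H^{-1})}\big),
\end{aligned}\\
\|v\|_{L^2_T(W^{2,6})}\le C\big(\|v_t\|_{L^2_T(H^1)}+\|h\|_{L^2_T(L^6)}\big).
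\end{gather*}
\end{lemma}

\begin{proof}
Galerkin's method, with the pivot space $L^2(\rho_0\,dy)$, gives a solution $w\in C([0,T];L^2)\cap L^2_T(H^1_0)$ of
\[
(\rho_0w)_t-\cL w=h_t,\qquad \rho_0w(0)=\cL v_0+h(0).
\]
It satisfies
\[
\frac12\frac d{dt}\int_\Omega\rho_0|w|^2dy+D(w)=\langle h_t,w\rangle.
\]
Since $\int\rho_0|w|^2\le CM_*D(w)$, multiplying by $e^{2\beta t}$ proves the first estimate for $w$, provided $\beta_0$ is small. The field $v=v_0+\int_0^tw\,d\tau$ solves the problem. The second estimate follows from Lemma \ref{A1}(i) and $H^1\hookrightarrow L^6$. For uniqueness, test the equation for the difference of two solutions with that difference.
\end{proof}

\end{document}
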